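\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tO}{\widetilde\Omega}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
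\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}
\title{\bf Uniqueness in Calder\'on's problem for piecewise smooth anisotropic conductivities with unknown interfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, in dimension $n\ge3$, the local Dirichlet-to-Neumann map determines a piecewise smooth anisotropic conductivity up to a bi-Lipschitz change of variables. The interfaces are unknown and the matrix has no prescribed structure. Edges and junctions may form any closed set of zero $(n-1)$-dimensional measure, and near this set only boundedness and ellipticity are required. The same conclusion follows from the vanishing of a misfit functional. Piecewise smooth conductivities of the form $\gamma A$, with $A$ given, are determined with no ambiguity, and with H\"older stability in finite-dimensional families.
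\end{abstract}

\section{Introduction}

We study Calder\'on's inverse conductivity problem for bodies made of several anisotropic materials. In a bounded domain $\Omega\subset\R^n$ free of sources, the electric potential solves
\begin{equation}\label{eq}
\dv(\sigma\nabla u)=0\qquad\text{in }\Omega,
\end{equation}
where the conductivity $\sigma(x)$ is a symmetric positive definite matrix. Voltages are applied and currents are read on a portion $\Sigma$ of $\p\Omega$. The outcome is the local Dirichlet-to-Neumann (D-N) map, and one asks how much of $\sigma$ it determines. The media met in electrical impedance tomography and in geophysical prospecting, such as muscle or layered rock, are both anisotropic and discontinuous. The position of the discontinuities is often what one most wants to find.

The question goes back to Calder\'on \cite{C}. In the isotropic case, uniqueness was proved by Kohn and Vogelius \cite{KV2} for piecewise analytic conductivities and by Sylvester and Uhlmann \cite{SU} for smooth ones with full data. Stability is logarithmic in general \cite{A,Ma}. It becomes Lipschitz for piecewise constant conductivities on a known partition \cite{AV}.

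In the anisotropic case, as Tartar observed (see \cite{KV1}), a change of variables fixing $\Sigma$ alters $\sigma$ but not the data. In the plane, with full data, this is the only obstruction even for bounded measurable conductivities \cite{ALP}. For $n\ge3$ some regularity is needed \cite{O2}, and the literature has developed in two directions.

The first direction seeks $\sigma$ up to a change of variables and excludes jumps. The real-analytic case was settled in \cite{LeU,LaU,LTU,LLS}, and rigidity near Euclidean and conformally Euclidean metrics in \cite{Lin,MS}. A recent preprint of OpenAI \cite{O1} obtains uniqueness for metrics that are smooth on the whole manifold.

The second direction allows jumps but restricts $\sigma$ to finitely many parameters in each subdomain. Lipschitz stability holds for $\sigma=\gamma A$, with $A$ and the partition known, when $\gamma$ is piecewise constant \cite{GS} or piecewise affine \cite{FGS}. In the latter paper Foschiatti, Gaburro and Sincich measure the error in the data by a misfit functional, which we adopt here. Uniqueness is known for piecewise constant matrices when the interfaces are curved and known \cite{AdHG}, or curved, nested and unknown \cite{AdHGS}. It is also known for piecewise polynomial matrices on known partitions with many flat faces \cite{Ca2}.

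Here we treat jumps and general anisotropy together. We show that if $\sigma_1$ and $\sigma_2$ are any two piecewise smooth anisotropic conductivities with the same local D-N map, then
\[
\sigma_2=\Psi_*\sigma_1\qquad\text{for a bi-Lipschitz map $\Psi$ which is the identity on }\Sigma .
\]
Thus Tartar's obstruction is the only one. The number, position, shape and topology of the subdomains are unknown, and so is the inaccessible part of the boundary. No curvature, nesting or jump condition is imposed on the interfaces.

The proof enlarges a region on which the two conductivities have already been identified. It has three ingredients:
\begin{itemize}
\item a local extension across a hypersurface near which both conductivities are smooth;
\item a way of crossing an interface, by changing the medium on the side already identified;
\item a global argument that copes with two unrelated systems of interfaces and with their singular sets.
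\end{itemize}
We identify points through the values of solutions with remote sources, as in \cite{LTU,LLS,O1}. Passing the data through a known region is the idea behind layer stripping \cite{KV2,AdHGS}.

The first ingredient is essentially the local extension theorem of \cite{O1}. That theorem is stated for Green's functions of globally smooth manifolds, and \cite{O1} is a preprint. We therefore give a complete proof in the form we need, and use no result of \cite{O1}. The general scheme is due to \cite{O1}: a mixed Green's kernel, its continuation off the diagonal, a transfer of solutions which reproduces affine functions, and a bootstrap in the radius. The central step is different. In \cite{O1} the kernel is continued to shrinking spheres and a density on them is estimated. We prove instead a single existence theorem, in the spirit of H\"ormander's $L^2$ method \cite{H2}, for the two equations in a thin neighbourhood of the diagonal. This theorem gives both the continuation and the uniform bound. Its positivity comes from a negatively curved conformal metric, through an identity of Pestov type (compare \cite{PSU}).

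In Section \ref{sec2} we state the assumptions, define the D-N map and the misfit functional, and give the main result (Theorem \ref{main}) with two corollaries. Section \ref{sec3} presents the technical tools and derives these statements from them. Section \ref{sec4} contains the proofs of the two extension results, Propositions \ref{smooth} and \ref{cross}.

\section{Misfit functional and the main result}\label{sec2}

\subsection{Assumptions about the domains}

Let $n\ge3$ and let $\Omega_1,\Omega_2\subset\R^n$ be bounded connected Lipschitz domains, possibly equal. Let $\Sigma$ be a non-empty open portion of both boundaries, near which the two domains coincide. We assume that $\Sigma$ is $C^\infty$ near one of its points. In smooth coordinates flattening $\Sigma$ there, let $D_0$ be a small open half ball lying outside the domains, and let $\Sigma_0\Subset\Sigma$ be its open flat face. The augmented domains
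\[
\tO_i=\Omega_i\cup\Sigma_0\cup D_0,\qquad i=1,2,
\]
are Lipschitz.

\subsection{A-priori information on the conductivities}

A \emph{conductivity} on an open set $U$ is a measurable symmetric matrix field $\sigma$ with $\lambda^{-1}I\le\sigma\le\lambda I$ for some $\lambda\geq1$. Smooth always means $C^\infty$.

\begin{definition}
A point $x\in U$ is \emph{regular} for $\sigma$ if there is a smooth hypersurface $\Gamma\ni x$ such that, near $x$, $\sigma$ is smooth up to $\Gamma$ from each side. The remaining points form a relatively closed set $Z(\sigma)$. We call $\sigma$ \emph{piecewise smooth} if $\cH^{n-1}(Z(\sigma))=0$, where $\cH^{n-1}$ is the Hausdorff measure.
\end{definition}

Points near which $\sigma$ is smooth are regular. The definition covers layered media, nested inclusions, and partitions into curved polyhedra. It also allows infinitely many subdomains accumulating on $Z(\sigma)$.

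We call $\sigma_i$ \emph{admissible} if it is piecewise smooth in $\Omega_i$ and smooth up to $\Sigma_0$. We extend it by $\sigma_i=I$ on $D_0$, which gives a piecewise smooth conductivity on $\tO_i$. We write $L_i=\dv(\sigma_i\nabla\,\cdot)$.

For a bi-Lipschitz map $\Psi$, set
\[
\Psi_*\sigma=\frac{D\Psi\,\sigma\,D\Psi^T}{|\det D\Psi|}\circ\Psi^{-1}.
\]
This operation preserves energies, solutions and Green's functions. The metric $g_i=(\det\sigma_i)^{1/(n-2)}\sigma_i^{-1}$ satisfies $L_i=\sqrt{\det g_i}\,\Delta_{g_i}$, and $\Psi_*\sigma_1=\sigma_2$ means $\Psi^*g_2=g_1$ almost everywhere. In particular,
\begin{equation}\label{lip}
\Psi_*\sigma_1=\sigma_2\quad\Longrightarrow\quad |D\Psi|+|D\Psi^{-1}|\le C(n,\lambda).
\end{equation}

\subsection{The local Dirichlet-to-Neumann map}

Let $H^{1/2}_{co}(\Sigma)$ be the space of $H^{1/2}$ boundary values with compact support in $\Sigma$. The local D-N map is defined by
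\[
\la\Lambda_i^\Sigma f,f'\ra=\int_{\Omega_i}\sigma_i\nabla u\cdot\nabla u'\,dx,\qquad f,f'\in H^{1/2}_{co}(\Sigma),
\]
where $u,u'\in H^1(\Omega_i)$ have traces $f,f'$ and $L_iu=0$.

\subsection{Misfit functional}

Let $G_i$ be the Green's function of $\tO_i$, so that $L_iG_i(\cdot,z)=-\delta_z$ with zero boundary values. It is symmetric and positive, it is bounded by $C|y-z|^{2-n}$, and it blows up at its pole \cite{LSW}. Fix non-empty open sets $D_y,D_z\Subset D_0$. Following \cite{FGS}, define
\begin{gather*}
\mathcal S(y,z)=\int_\Sigma\big[G_2(\cdot,z)\,\sigma_1\nabla G_1(\cdot,y)\cdot\nu-G_1(\cdot,y)\,\sigma_2\nabla G_2(\cdot,z)\cdot\nu\big]\,dS,\\
\mathcal J(\sigma_1,\sigma_2)=\int_{D_y\times D_z}|\mathcal S(y,z)|^2\,dy\,dz,
\end{gather*}
where $\nu$ is the outer normal to $\Omega_i$ and the surface integral is a duality pairing. Green's formula in $D_0$ gives $\mathcal S=G_2-G_1$. This function is harmonic in each variable in $D_0$. Hence
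\begin{equation}\label{JG}
\mathcal J(\sigma_1,\sigma_2)=0\quad\Longleftrightarrow\quad G_1=G_2\ \text{ on }D_0\times D_0 .
\end{equation}

\subsection{Uniqueness and stability}

\begin{theorem}\label{main}
Let $n\ge3$ and let $\sigma_1,\sigma_2$ be admissible conductivities on $\Omega_1,\Omega_2$.
\begin{enumerate}
\item[(a)] If $\mathcal J(\sigma_1,\sigma_2)=0$, there is a bi-Lipschitz homeomorphism $\Psi:\overline\Omega_1\to\overline\Omega_2$, equal to the identity on $\Sigma_0$, such that $\Psi_*\sigma_1=\sigma_2$.
\item[(b)] $\Lambda_1^\Sigma=\Lambda_2^\Sigma$ if and only if there is such a $\Psi$ which is the identity on all of $\Sigma$.
\end{enumerate}
\end{theorem}

Within a conformal class no ambiguity is left.

\begin{corollary}\label{conf}
Let $\Omega_1=\Omega_2$ and let $\sigma_i=\gamma_iA$ be admissible, with $\gamma_1,\gamma_2$ scalar and $A$ a common matrix field. If $\Lambda_1^\Sigma=\Lambda_2^\Sigma$, or if $\mathcal J(\sigma_1,\sigma_2)=0$, then $\sigma_1=\sigma_2$.
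\end{corollary}

C\^arstea \cite{Ca1} showed how uniqueness yields H\"older stability in analytic families. His argument gives the following.

\begin{corollary}\label{stab}
Let $a\mapsto\sigma_a\in L^\infty(\Omega)$ be a real-analytic family of admissible conductivities, defined on an open set $\mathcal A\subset\R^N$. Assume that $\sigma_a$ and $\sigma_b$ are not related as in Theorem \ref{main}(a) when $a\ne b$. This holds for every injective family $\sigma_a=\gamma_aA$. Then for each compact $\mathcal K\subset\mathcal A$ there are $C,\alpha>0$ such that
\[
\|\sigma_a-\sigma_b\|_{L^\infty(\Omega)}\le C\,\mathcal J(\sigma_a,\sigma_b)^{\alpha},\qquad a,b\in\mathcal K.
\]
\end{corollary}

\begin{remark}
The exponent $\alpha$ is not explicit, whereas \cite{FGS} obtains $\alpha=1/2$ for its class and allows $A$ to be merely Lipschitz. We make no claim for Lipschitz coefficients, or for interfaces that are rough on a set of positive area.
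\end{remark}

\section{Proof of the main result}\label{sec3}

\subsection{Technical tools}

We use two elementary facts about a relatively closed set $Z$ with $\cH^{n-1}(Z)=0$. It does not disconnect any connected open set. Moreover, a continuous map on a ball which is locally $C$-Lipschitz off $Z$ is $C$-Lipschitz. Both hold because almost every line in a given direction misses $Z$.

We also use the standard regularity for transmission problems. Near a regular point, solutions are smooth up to $\Gamma$ from each side and satisfy Schauder estimates there (see for instance \cite{LiV}).

\subsubsection{Continuation through two systems of interfaces}

\begin{lemma}\label{cont}
Let $\sigma_1,\sigma_2$ be piecewise smooth in a connected open set $U$, and let $V\subset U$ be open and non-empty. Suppose that $V$ contains every point $q\in U$ with the following property:
\begin{itemize}
\item[$(*)$] there is a smooth hypersurface $\Gamma\ni q$ such that, near $q$, both conductivities are smooth up to $\Gamma$ from each side, and one side lies in $V$.
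\end{itemize}
Then $U\setminus V$ has Lebesgue measure zero.
\end{lemma}

\begin{proof}
Suppose that both conductivities are smooth in a connected open set $N$ which meets $V$. Then $N\subset V$. Otherwise some ball in $N\cap V$ would have a boundary point in $N\setminus V$, and this point would satisfy $(*)$.

Let $U^*$ be the open set of points which are regular for both conductivities with one and the same hypersurface. If $q\in U^*\cap\overline V$, then $V$ meets one side of this hypersurface near $q$. So $V$ contains that side, and $q\in V$. Thus $V\cap U^*$ is open and closed in $U^*$.

It remains to show that $U^*$ is connected and has full measure. The set $U\setminus(Z(\sigma_1)\cup Z(\sigma_2))$ has both properties. Near any of its points, let $\Gamma_1,\Gamma_2$ be the hypersurfaces of the two conductivities. A point outside $U^*$ must belong to $\Gamma_1\cap\Gamma_2$, and cannot be interior to this set relative to $\Gamma_1$. These points form a closed nowhere dense subset of $\Gamma_1$. Such a set has measure zero and does not disconnect small neighbourhoods.
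\end{proof}

As a consequence, \emph{unique continuation} holds for piecewise smooth conductivities: a solution $u$ in a connected open set which vanishes on an open subset vanishes identically. Indeed, apply the lemma to the interior $V$ of $\{u=0\}$. Near a point satisfying $(*)$, $u$ also solves the equation whose coefficient is a smooth extension of $\sigma$ from the other side. So $u$ vanishes there by the classical theorem.

\subsubsection{Coordinates given by solutions}

Fix a ball $O\Subset D_0$. For $f\in C_c^\infty(O)$, put $u_i^f=\int G_i(\cdot,y)f(y)\,dy$. This function is continuous up to $\p\tO_i$ and vanishes there.

\begin{lemma}\label{charts}
{\rm(a)} The functions $u_i^f$ separate the points of $\tO_i$.

{\rm(b)} Let $p_i\in\tO_i\setminus\overline O$ be regular for $\sigma_i$, $i=1,2$. There are $f^1,\dots,f^n$ such that, for both $i$, the map $(u_i^{f^1},\dots,u_i^{f^n})$ is a bi-Lipschitz chart near $p_i$. In this chart $p_i$ is still regular for the transported conductivity.
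\end{lemma}

\begin{proof}
(a) If $x\ne x'$ were not separated, then $G_i(x,\cdot)=G_i(x',\cdot)$ on $O$, and hence on $\tO_i\setminus\{x,x'\}$. But only the first function is unbounded near $x$.

(b) Drop the index $i$, flatten the hypersurface to $\{x_n=0\}$, and write $\nabla^\pm$ for the one-sided gradients. We claim that the vectors $\nabla^+u^f(p)$ span $\R^n$.

Suppose they are all orthogonal to $e$. The function $y\mapsto e\cdot\nabla_x^+G(p,y)$ is a solution in $\tO\setminus\{p\}$ and vanishes on $O$, so it vanishes identically. Any solution $u$ near $p$ can be written there as $u=-\int G(\cdot,y)L(\zeta u)\,dy$, with a cutoff $\zeta$ equal to $1$ near $p$. Hence $e\cdot\nabla^+u(p)=0$. On the other hand, under dilation about $p$ the coefficient converges smoothly, on each side, to a constant. The limit equation has piecewise linear solutions with arbitrary $\nabla^+$. By the Schauder estimates these can be approximated, together with their gradients, by solutions of the dilated equations. Thus $e=0$.

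It follows that $\det(\nabla^+u_i^{f^k}(p_i))$ is a non-zero polynomial in $(f^1,\dots,f^n)$ for each $i$. Choose the sources so that neither polynomial vanishes. By the transmission conditions, the determinant on the other side is the same one multiplied by $\sigma^+_{nn}/\sigma^-_{nn}>0$. So the two halves of the map are local diffeomorphisms which agree on $\{x_n=0\}$ and send the two sides to opposite sides of its image. This proves (b).
\end{proof}

\subsubsection{Local extension}

The next two propositions are proved in Section \ref{sec4}.

\begin{proposition}[Smooth extension]\label{smooth}
Let $\sigma_1,\sigma_2$ be smooth conductivities near $0\in\R^n$, and let $W$ be one side of a smooth hypersurface through $0$. Let $G_1,G_2$ be symmetric kernels defined near $(0,0)$, with $L_iG_i(\cdot,z)=-\delta_z$ and $|G_i(y,z)|\le C|y-z|^{2-n}$. Assume that
\begin{equation}\label{match}
\sigma_1=\sigma_2\ \text{ on }W,\qquad G_1=G_2\ \text{ on }W\times W.
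\end{equation}
Then near $0$ there is a diffeomorphism $\Psi$, equal to the identity on $W$, with $\Psi_*\sigma_1=\sigma_2$.
\end{proposition}

\begin{proposition}[Extension across an interface]\label{cross}
Identify open subsets of $\tO_1$ and $\tO_2$ with a neighbourhood of $0$ by bi-Lipschitz charts, and transport the conductivities and the Green's functions. Suppose that both conductivities are smooth up to a hypersurface $\Gamma\ni0$ from each side, and that \eqref{match} holds for one side $W$. Then near $0$ there is a bi-Lipschitz map $\Psi$, equal to the identity on $W$, with $\Psi_*\sigma_1=\sigma_2$.
\end{proposition}

\subsection{Proof of Theorem \ref{main} and of the corollaries}

\begin{proof}[Proof of Theorem \ref{main}]
Assume that $\mathcal J(\sigma_1,\sigma_2)=0$, and write $Z_i=Z(\sigma_i)$.

\emph{Step 1: the identified region.} The map $x\mapsto(u_i^f(x))_f$ is continuous on the closure of $\tO_i$ and vanishes exactly on the boundary. It is injective inside, by Lemma \ref{charts}. So it embeds the one-point compactification of $\tO_i$. Therefore the relation
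\[
u_1^f(x_1)=u_2^f(x_2)\qquad\text{for all }f\in C_c^\infty(O)
\]
is the graph of a homeomorphism $\Psi:F_1\to F_2$ between relatively closed sets $F_i\subset\tO_i$. By \eqref{JG}, $\Psi$ is the identity on $D_0$.

Consider the open set of points having a neighbourhood in $F_1$ on which $\Psi$ is bi-Lipschitz and $\Psi_*\sigma_1=\sigma_2$. Let $W_1$ be its component containing $D_0$. Then $W_2=\Psi(W_1)$ is the analogous set for $\Psi^{-1}$. Also, $\Psi$ maps $\p W_1$ onto $\p W_2$, boundaries being taken relative to $\tO_i$. We have
\begin{equation}\label{GG}
G_1(x,y)=G_2(\Psi x,\Psi y),\qquad x,y\in W_1 .
\end{equation}
For $y\in O$ this is the definition of $\Psi$. The general case follows by unique continuation in $y$.

\emph{Step 2: if $p_1\in\p W_1$, then $p_1\in Z_1$ or $\Psi(p_1)\in Z_2$.} Suppose that $p_1$ and $p_2=\Psi(p_1)$ are both regular. In the charts of Lemma \ref{charts}(b), $\Psi$ is the identity wherever it is defined. Let $B$ be a small ball about the common image of $p_1$ and $p_2$, and let $V\subset B$ be the part corresponding to $W_1$. On $V$ the conductivities agree, and by \eqref{GG} so do the Green's functions.

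Let $q\in B$ satisfy $(*)$. Proposition \ref{cross} gives a map $\Psi'$ near $q$. The solutions $u_2^f\circ\Psi'-u_1^f$ vanish on one side of $\Gamma$, and hence near $q$. So $\Psi'=\Psi$ near $q$, and $q\in V$. By Lemma \ref{cont}, $V$ has full measure in $B$. Since $F_1$ is closed, $\Psi$ is defined and equal to the identity on all of $B$, and $\sigma_1=\sigma_2$ almost everywhere in $B$. Hence $p_1\in W_1$, a contradiction.

\emph{Step 3: the singular sets.} Let $p_1\in\p W_1\setminus Z_1$. Choose a ball $B$ about $\Psi(p_1)$ so small that $\Psi^{-1}(B\cap F_2)$ misses $Z_1$. By Step 2, $\p W_2\cap B\subset Z_2$. The connected set $B\setminus Z_2$ meets $W_2$, so it is contained in $W_2$. Thus $B\subset F_2$, and $\Psi^{-1}$ is Lipschitz on $B$ by \eqref{lip}. Near $p_1$, the set $\p W_1$ is therefore contained in a Lipschitz image of $Z_2\cap B$.

We conclude that $\cH^{n-1}(\p W_1)=0$. This set does not disconnect $\tO_1$, so $W_1=\tO_1\setminus\p W_1$ and $F_1=\tO_1$. The same holds for the index $2$. By \eqref{lip}, $\Psi$ and $\Psi^{-1}$ are locally Lipschitz everywhere, with a uniform constant. As $\Psi$ fixes $D_0\cup\Sigma_0$, it maps $\Omega_1$ onto $\Omega_2$. Since these domains are Lipschitz, $\Psi$ is bi-Lipschitz up to the boundary. This proves (a).

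\emph{Step 4: proof of (b).} If $\Psi$ exists, a change of variables in the energy gives $\Lambda_1^\Sigma=\Lambda_2^\Sigma$.

Conversely, assume this equality and take $f\in C_c^\infty(D_0)$. Let $u\in H_0^1(\tO_1)$ solve $L_1u=-f$. Its trace on $\p\Omega_1$ is supported in $\overline\Sigma_0$. Keep $u$ in $D_0$, and replace it in the body by the $L_2$-solution in $\Omega_2$ with the same trace. The new function solves $L_2u=-f$ weakly in $\tO_2$. So $G_1=G_2$ on $D_0\times D_0$, and (a) provides $\Psi$.

Now let $f$ be Lipschitz with compact support in $\Sigma$, and let $v_i$ be the $L_i$-solution in $\Omega_i$ with trace $f$. The $L_1$-solution $v_1-v_2\circ\Psi$ has zero Cauchy data on $\Sigma_0$. Extending it by zero to $D_0$, we see that it vanishes. Thus $f=f\circ\Psi$ on $\Sigma$ for all such $f$, and $\Psi$ fixes $\Sigma$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{conf}]
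Let $\Psi$ be the map constructed above. We apply Lemma \ref{cont} in $\tO_1$ to the interior $V$ of its fixed point set. The local argument is that of Lionheart \cite{Lio}.

Let $q$ satisfy $(*)$. On the other side of $\Gamma$, $\Psi$ is an isometry from $g_1$ to $g_2$ which fixes $\Gamma$. It is the identity in the respective boundary normal coordinates, so it is smooth up to $\Gamma$. Since $g_2$ is conformal to $g_1$, we have $\Psi^*g_1=e^{2v}g_1$ with $v$ smooth. As $\Psi$ fixes $\Gamma$ and its sides, $v=0$ and $D\Psi=I$ on $\Gamma$. Comparing second fundamental forms gives $dv=0$ there.

The transformation laws of the Levi-Civita connection and of the Schouten tensor express $D^2\Psi$ and $D^2v$ as smooth functions of $(x,\Psi,D\Psi,v,dv)$. By uniqueness for ordinary differential equations along curves leaving $\Gamma$, $\Psi$ is the identity near $q$. So $V$ is dense, $\Psi$ is the identity, and $\sigma_1=\sigma_2$.
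\end{proof}

\begin{proof}[Proof of Corollary \ref{stab}]
Let $\Gamma_0$ be the fundamental solution of $-\Delta$, and let $\zeta\in C_c^\infty(D_0)$ equal $1$ near $\overline D_y$. For $y\in D_y$,
\[
G_a(\cdot,y)=\zeta\Gamma_0(\cdot-y)-L_a^{-1}\big([\Delta,\zeta]\Gamma_0(\cdot-y)\big).
\]
The inverse $L_a^{-1}:H^{-1}\to H^1_0$ is analytic in $a$. Hence $\mathcal J(\sigma_a,\sigma_b)=\|G_a-G_b\|^2_{L^2(D_y\times D_z)}$ is real-analytic in $(a,b)$. By Theorem \ref{main} it vanishes only for $a=b$. \L ojasiewicz's inequality \cite{Lo} bounds the distance to the zero set of an analytic function, on compact sets, by a power of the function. So $|a-b|\le C\mathcal J(\sigma_a,\sigma_b)^\alpha$ on $\mathcal K\times\mathcal K$, and the estimate follows. The assertion about families $\gamma_aA$ is contained in the proof of Corollary \ref{conf}.
\end{proof}

\section{Proof of technical propositions}\label{sec4}

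\subsection{Crossing an interface}

We use the boundary determination theorem of Lee and Uhlmann \cite{LeU}. For a smooth metric in dimension $n\ge3$, the D-N map is a pseudodifferential operator. Its full symbol on an open part of the boundary determines there the Taylor series of the metric in boundary normal coordinates.

\begin{proof}[Proof of Proposition \ref{cross}, assuming Proposition \ref{smooth}]
We may take $W=\{x_n<0\}$. Let $V\subset W$ be a small half ball centred at $0$. For $u\in H^1(V)$ put
\[
E_i(u)=\min\Big\{\int_{\tO_i\setminus V}\sigma_i\nabla w\cdot\nabla w\ :\ w\in H^1_0(\tO_i),\ w|_V=u\Big\}.
\]
The form $\int_V\sigma_i\nabla u\cdot\nabla u+E_i(u)$ is the square of an equivalent Hilbert norm on $H^1(V)$. For $f\in C_c^\infty(V)$,
\begin{equation}\label{dual}
\iint G_i(y,z)f(y)f(z)\,dy\,dz=\sup_{u\in H^1(V)}\Big(2\int_Vfu-\int_V\sigma_i\nabla u\cdot\nabla u-E_i(u)\Big).
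\end{equation}
By \eqref{match}, the two dual norms agree on $C_c^\infty(V)$, which is dense in $H^1(V)^*$. Hence the norms agree, and $E_1=E_2$.

On traces supported near $0$, $E_i$ is the D-N form of $\tO_i\setminus\overline V$. Compare it with the D-N map of a small smooth domain in $\{x_n>0\}$ whose boundary coincides with $\Gamma$ near $0$. The difference of the two solutions vanishes on $\Gamma$ near $0$, so it is smooth up to $\Gamma$ there. Thus the D-N maps of this small domain for $\sigma_1$ and $\sigma_2$ have the same full symbol near $0$.

Change each chart by the bi-Lipschitz map which is the identity on $W$ and is given by the boundary normal coordinates of $g_i$ on $\{x_n\ge0\}$. By \cite{LeU}, $\sigma_1$ and $\sigma_2$ now have the same Taylor series along $\Gamma$ from above, near $0$. So there is a single conductivity $\sigma'$ on $V$ which continues both of them smoothly across $\Gamma$ near $0$.

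Replace $\sigma_1$ and $\sigma_2$ by $\sigma'$ in $V$. This does not affect $E_1=E_2$. By \eqref{dual}, the new Green's functions agree on $V\times V$. Proposition \ref{smooth} gives a diffeomorphism near $0$ which is the identity on $W$ and relates the modified conductivities. It preserves the two sides of $\Gamma$, so it also relates the unmodified ones.
\end{proof}

The rest of the paper is the proof of Proposition \ref{smooth}.

\subsection{The transfer kernel}\label{transfer}

Choose coordinates with $W=\{x_n<0\}$ and $\sigma_1(0)=\sigma_2(0)=I$. For small $r>0$ we replace $\sigma_i$ and $G_i$ by the dilates $\sigma_i(rx)$ and $r^{n-2}G_i(ry,rz)$, without changing notation. The hypotheses then hold on any fixed ball, with the same bound for $G_i$, and $\sigma_i\to I$ in $C^\infty$ as $r\to0$. \emph{All constants below are independent of small $r$.}

On functions of $(y,z)$, $L_1$ acts in $y$ and $L_2$ acts in $z$, unless a superscript says otherwise. A \emph{joint solution} is a function annihilated by both; it is smooth, since $L_1+L_2$ is elliptic. By \eqref{match},
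\[
K(y,z)=G_1(y,z)\quad\text{if }z\in W,\qquad K(y,z)=G_2(y,z)\quad\text{if }y\in W
\]
defines a joint solution for $y\ne z$. We continue it by the method of doubly orthogonal bases \cite{Z,O1}.

\begin{lemma}\label{bases}
Let $V_0\subset V\Subset V_1$ be balls and let $U_0,U\subset U_1$ be open sets. Suppose that for some $\alpha,\beta\in(0,1)$ with $\alpha+\beta>1$,
\begin{alignat}{2}
\sup_U|u|&\le C\sup_{U_0}|u|^\alpha\,\sup_{U_1}|u|^{1-\alpha}&\qquad&\text{if }L_1u=0\text{ in }U_1,\label{alpha}\\
\sup_V|u|&\le C\|u\|_{L^2(V_0)}^\beta\|u\|_{L^2(V_1)}^{1-\beta}&&\text{if }L_2u=0\text{ in }V_1.\label{beta}
\end{alignat}
Let $K$ be a joint solution on $(U_1\times V_0)\cup(U_0\times V_1)$ with $|K|\le1$. Then there is a joint solution on $U\times V$, bounded by a constant, which equals $K$ on $(U\cap U_0)\times V$.
\end{lemma}

\begin{proof}
The restriction to $L^2(V_0)$ is compact and injective on the space of $L_2$-solutions in $L^2(V_1)$. So this space has an orthonormal basis $(e_k)$ which is orthogonal in $L^2(V_0)$, with norms $\lambda_k\in(0,1]$ there, tending to zero. Put
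\[
c_k(y)=\lambda_k^{-2}\int_{V_0}K(y,z)e_k(z)\,dz .
\]
These are $L_1$-solutions in $U_1$, and $\sum\lambda_k^2c_k^2\le C$ by Bessel's inequality. For $y\in U_0$ they are the coefficients of $K(y,\cdot)$, so $\sum c_k^2\le C$ on $U_0$.

Let $I_j=\{k:e^{-j-1}<\lambda_k\le e^{-j}\}$. Apply \eqref{alpha} and \eqref{beta} to linear combinations over $I_j$ with unit coefficient vector. This gives
\[
\sup_U\Big(\sum_{I_j}c_k^2\Big)^{1/2}\le Ce^{j(1-\alpha)},\qquad \sup_V\Big(\sum_{I_j}e_k^2\Big)^{1/2}\le Ce^{-j\beta}.
\]
Hence $\sum_j\sum_{I_j}c_k(y)e_k(z)$ converges uniformly on $U\times V$.
\end{proof}

If $U_1$ is connected and $U\Subset U_1$, then \eqref{alpha} holds with some $\alpha>0$, by propagation of smallness \cite{ARRV}. We also need nearly sharp exponents. Fix a centre $a$ and radii $r_1<r_2<r_3<r_4$. For small $r$:
\begin{itemize}
\item \eqref{beta} holds for the balls of radii $r_1,r_2,r_3$, with any $\beta<\log(r_3/r_2)/\log(r_3/r_1)$;
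\item \eqref{alpha} holds for the shells $U_1,U,U_0$ of outer radius $r_4$ and inner radii $r_1,r_2,r_3$, with any $\alpha<\log(r_2/r_1)/\log(r_3/r_1)$.
\end{itemize}
Both follow in the usual way from the Carleman estimate \cite[Theorem 8.3.1]{H1}, with cutoffs in thin shells. One takes the weight $F(\log|x-a|)$, where $F(s)=\mp s+\epsilon s^2$ and $\epsilon>0$ is small. Since $F'\ne0$ and $F''>0$, this weight satisfies H\"ormander's condition strictly for $\Delta$. It therefore does so uniformly for operators close to $\Delta$.

\begin{lemma}\label{kernel}
{\rm(a)} There is $c_0>0$ such that, for small $r$, every $L_1$-solution $u$ in $B_2$ agrees on $W\cap B_{c_0}$ with an $L_2$-solution $Tu$ in $B_{c_0}$.

{\rm(b)} Let $R_0,\varrho>0$. For small $r$ there are smooth kernels $k,k'$ on $B_{R_0}\times B_{R_0}$, supported in $|y-z|\le\varrho$, with $|k|\le C(R_0,\varrho)$ and $L_2k=L_1k'$. They satisfy
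\begin{equation}\label{repro}
\int k(y,z)u(y)\,dy=u(z)
\end{equation}
whenever $z\in W\cap B_{R_0-\varrho}$ and $L_1u=0$ near $\overline B_\varrho(z)$.
\end{lemma}

\begin{proof}
Call a joint solution a \emph{continuation} if it equals $K$ at all points of its domain with $y\in W$ or $z\in W$.

For $R>0$, apply Lemma \ref{bases} with
\[
U_1=\{R/2<|y|<3R\},\qquad U_0=U_1\cap W,\qquad U=\{R<|y|<2R\},
\]
and with the balls centred at $-Re_n/8$ of radii $R/8$, $R/8+c_0R$ and $R/4$. Here $\alpha>0$ depends only on $n$, and $\beta$ is close to $1$ when $c_0=c_0(n)$ is small. Using unique continuation in $y$, we obtain a bounded continuation on
\begin{equation}\label{crude}
\{R<|y|<2R\}\times B_{c_0R}.
\end{equation}
Take $R=1$ and $\zeta\in C_c^\infty(B_2)$ equal to $1$ near $\overline B_1$. Then $Tu(z)=-\int K(y,z)L_1(\zeta u)\,dy$ proves (a).

Next fix a point $a$ with $a_n=-1$, and numbers $\ell\ge1/2$ and $\epsilon>0$. For large $R$, let $V_0,V,V_1$ be the balls about $a$ of radii $1/4$, $\ell$ and $c_0R/2$. Let $U_1,U,U_0$ be the shells about $a$ with outer radius $7R/4$ and inner radii $(1+\epsilon)/4$, $(1+2\epsilon)\ell$ and $5R/4$. We know $K$ on $U_1\times V_0$, and on $U_0\times V_1$ by \eqref{crude}. We may take $\alpha$ and $1-\beta$ as close as we wish to
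\[
\frac{\log(4\ell)+\log\frac{1+2\epsilon}{1+\epsilon}}{\log R+O(1)}\qquad\text{and}\qquad\frac{\log(4\ell)}{\log R+O(1)},
\]
respectively. So $\alpha+\beta>1$ for large $R$. Lemma \ref{bases}, with unique continuation first in $y$ and then in $z$, gives a bounded continuation on $U\times V$. Exchanging the roles of $(y,L_1)$ and $(z,L_2)$ gives one on $V\times U$.

If $y\ne z$ and $y_n,z_n\ge-1/2$, there is $a$ in the plane $\{a_n=-1\}$ with $|y-a|\ne|z-a|$. So finitely many such products cover the compact set
\[
\{|y|,|z|\le R_0+1,\ \ y_n,z_n\ge-1/2,\ \ |y-z|\ge\varrho/4\}.
\]
The continuations agree on overlaps. Indeed, the intersection of two first factors is invariant under the rotations about a line in $\{x_n=-1\}$. Each of its components therefore meets $W$, where both continuations equal $G_2(\cdot,z)$. We have thus continued $K$, with a uniform bound, to $\{|y|,|z|<R_0+1,\ |y-z|>\varrho/4\}$.

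Let $\zeta$ be smooth, equal to $0$ on $B_{\varrho/2}$ and to $1$ outside $B_\varrho$. Put
\[
k=-L_1\big(\zeta(y-z)K\big),\qquad k'=-L_2\big(\zeta(y-z)K\big).
\]
The bound for $k$ follows from interior estimates. For $z\in W$ we have $k(\cdot,z)-\delta_z=L_1((1-\zeta)G_1)$, which gives \eqref{repro}.
\end{proof}

Let $u_1,u_2$ be solutions for $L_1,L_2$ in $B_{R_0}$ which agree on $W$. Then
\begin{equation}\label{pairs}
\int k(y,z)u_1(y)\,dy=u_2(z),\qquad z\in B_{R_0-\varrho}.
\end{equation}
Indeed, the left-hand side is an $L_2$-solution because $L_2k=L_1k'$, and it equals $u_2$ on $W$.

\subsection{Normalisation and a family of tubes}\label{tubes}

Return for a moment to the undilated coordinates. By perturbation from harmonic polynomials, we find near $0$ the following $L_1$-solutions:
\begin{itemize}
\item $\xi=(\xi^1,\dots,\xi^n)$, with $\xi(0)=0$ and $D\xi(0)=I$;
\item $w^1,\dots,w^N$, with zero $1$-jets at $0$, whose Hessians at $0$ form a basis of the trace-free symmetric matrices.
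\end{itemize}
Lemma \ref{kernel}(a), used at one fixed scale, gives $L_2$-solutions $T\xi$ and $Tw^j$ which agree with them on $W$. The map $\xi^{-1}\circ T\xi$ is a local diffeomorphism equal to the identity on $W$. We push $\sigma_2$, $G_2$ and $Tw^j$ forward by it. The hypotheses are preserved, and now $L_1\xi=L_2\xi=0$. \emph{It remains to prove that $h=\sigma_2-\sigma_1$ vanishes near $0$.}

Dilate again, replacing $\xi$ by $r^{-1}\xi(rx)$ and $w^j$ by $r^{-2}w^j(rx)$, and likewise $Tw^j$. Then apply the fixed volume-preserving change of variables $x\mapsto(x',\frac12-x_n-4|x'|^2)$. The point of interest becomes $p=e_n/2$, and the complement of $W$ becomes
\[
\cU=\{x_n\le\tfrac12-4|x'|^2\}.
\]
On $\overline B_2$ the functions $\sigma_i,\xi,w^j,Tw^j$ converge in $C^\infty$ as $r\to0$. The limit of $\xi$ is a chart, and $h\to0$. Lemma \ref{kernel}(b) and \eqref{pairs} hold in the new coordinates for $z\in B:=B_1$, with $\varrho$ as small as we wish. Note that
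\begin{equation}\label{geom}
\cU\cap\{x_n\ge0\}\subset\overline B_{1/2},\qquad \cU\cap\{0\le x_n\le\tfrac14\}\subset\{|x|^2\le\tfrac18\}.
\end{equation}

Let $E=\{x_n>1/5,\ |x|<3/4\}$. Choose $\chi,\chi_1\in C_c^\infty(B\cap\{x_n>0\})$ with values in $[0,1]$, such that $\chi=1$ near $\overline E$ and $\chi_1=1$ near $\supp\chi$. From now on $L_2$ and $g_2$ refer to the conductivity $\sigma_1+\chi_1h$. This makes no difference near $\supp\chi$.

We now define the radius of the tubes. Let $M$ be a large constant. Choose a smooth non-decreasing $\eta$ on $[0,1]$ with $\eta=0$ on $[0,1/6]$, $\eta(1/5)=1$ and $\eta''\ge M\eta'$. For $s\ge0$ and $m=\lfloor s\rfloor$, put
\[
\psi_s(v)=v+v^2+\dots+v^m+(s-m)v^{m+1},\qquad t=t_s=t_0\exp\big(-\psi_s(\eta(|x|^2))\big),
\]
where $t_0\le1/e$ is a small constant. The function $t_s$ is non-increasing in $|x|$ and in $s$, and it equals $t_0$ for $|x|^2\le1/6$. For each $s$ it has a positive lower bound, but $t_s\to0$ on $\{|x|^2\ge1/5\}$ as $s\to\infty$. Comparing coefficients gives $\psi_s^{(j)}\le C_j(1+\psi_s)^{j+1}$ on bounded intervals. Hence
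\begin{equation}\label{logt}
|\p^\alpha\log t|\le C_\alpha|\log t|^{C_\alpha},\qquad\text{uniformly in $s$ and $t_0$.}
\end{equation}

On $B$, set
\[
\rho=-\log(1-|x|^2)+e^{2M|x|^2}-\log t,\qquad \tau=e^{-\rho},\qquad \tilde g_i=e^{2\rho}g_i .
\]
These metrics are complete. We claim that, for $M$ large,
\begin{equation}\label{curv}
\sec(\tilde g_1)\le-ct^2,\qquad \dv V-|V|^2\ge ct^2\quad\text{for }V=\tfrac{n-2}{2}\nabla\rho,
\end{equation}
where all operations refer to $\tilde g_1$.

To see this, write $\rho=F(u)$ with $u=|x|^2$. Then $F'\ge2M$, and $\min(F'',F'^2)$ is at least $MF'$ and at least $(1-u)^{-2}$. With respect to $g_1$ we have $\Hess u\ge(c_1-C_1|\nabla u|^2)g_1$. For a $2$-plane $\Pi$, the formula for a conformal change reads
\[
-e^{2\rho}\sec_{\tilde g_1}(\Pi)=-\sec_{g_1}(\Pi)+F''|\nabla^\Pi u|^2+F'^2|\nabla^\perp u|^2+F'\operatorname{tr}_\Pi\Hess u .
\]
For large $M$ this is at least $\frac12(1-u)^{-2}|\nabla u|^2+4c_1M-C\ge c(1-u)^{-2}$. In the same way $\Delta_{g_1}\rho\ge c(1-u)^{-2}$. Finally,
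\[
e^{2\rho}(\dv V-|V|^2)=\tfrac{n-2}2\Delta_{g_1}\rho+\tfrac{(n-2)^2}4|\nabla\rho|_{g_1}^2 .
\]
This proves \eqref{curv}, and we fix $M$.

Let $d$ be the distance of $\tilde g_1$, and define the tubes
\[
\cT_s(a)=\{(y,z)\in B\times B:\ d(y,z)<a\},\qquad 0<a\le1 .
\]
For small $t_0$, \eqref{logt} shows that $t$ and $\tau$ vary by a bounded factor along the geodesic joining $y$ to $z$. So it does not matter at which of its points they are evaluated. The Euclidean width of $\cT_s(a)$ is comparable to $a\tau$, and $\tau$ is comparable to $t$ on compact subsets of $B$.

\subsection{An $L^2$ existence theorem in the tubes}

Put $\Phi=d^2/2$ and $\delta=\frac12-\Phi$. Let $b_0$ be smooth and non-decreasing, with $b_0(v)=1$ for $v\le0$ and $b_0(v)=v$ for $v\ge2$. For $0<\eps\le1/32$ and a large constant $\kappa$, define the following functions of $\Phi$:
\[
\delta_\eps=\eps\,b_0\big((\tfrac18-\Phi)/\eps\big),\qquad\theta=\kappa(\delta^{-3}+\delta_\eps^{-3}),\qquad\phi_\eps=\int_0^\Phi\theta .
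\]
Primes denote derivatives in $\Phi$. Uniformly in $\eps$ and $\kappa$,
\begin{equation}\label{theta}
\theta\ge\kappa,\qquad\theta'\ge0,\qquad|\theta^{(j)}|\le C_j\,\theta\,(\theta/\kappa)^{j/2}.
\end{equation}
On $\cT_s(1/4)$ the weight $\phi_\eps$ does not depend on $\eps$, and $\theta\le C\kappa$. Where $d\ge5/8$, we have $\phi_\eps\to\infty$ as $\eps\to0$.

\begin{proposition}\label{L2}
There are $\kappa$, $t_0$, $m_0$ and $C$, independent of $r$, $s$ and $\eps$, with the following property. Assume that
\begin{equation}\tag{$H_s$}
|\p^\alpha(\chi_1h)|\le t_s^{(n+1)/2}\quad\text{in }B,\qquad|\alpha|\le m_0 .
\end{equation}
Let $f_1,f_2$ be smooth in $\cT_s(1)$, with $L_2f_1=L_1f_2$, and suppose that the right-hand side below is finite. Then there is a smooth $U$ with $L_1U=f_1$, $L_2U=f_2$ and
\begin{equation}\label{est}
\iint_{\cT_s(1)}\tau^{-4}U^2e^{-\phi_\eps}\,dy\,dz\le C\iint_{\cT_s(1)}t^{-2}(f_1^2+f_2^2)e^{-\phi_\eps}\,dy\,dz .
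\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: midpoint coordinates.} By \eqref{curv} and the Cartan--Hadamard theorem, the map
\[
(x,\omega)\mapsto(y,z)=\big(\exp_x(-\omega/2),\exp_x(\omega/2)\big)
\]
identifies the open unit ball bundle of $(B,\tilde g_1)$ with $\cT_s(1)$, and $d=|\omega|$. Let $dm$ be the Liouville measure. Let $X_a$ and $\p_a$ be the horizontal and vertical derivatives in an orthonormal frame $(e_a)$, with repeated derivatives taken covariantly. Then $X$ commutes with $\p$ and with $\omega$, and it is antisymmetric for $dm$. On functions,
\[
[X_a,X_b]=-\la\mathrm{Rm}(e_a,e_b)\omega,\p\ra .
\]

To measure errors, we use the charts obtained by rescaling the balls $B_{(1-|x|)/2}(x)$ to unit size, with $(e_a)$ the orthonormalised coordinate frame. A function of $(x,\omega)$ is $\cO(t^j)$ if it is bounded by $Ct^j|\log t|^C$, together with its derivatives up to the finite order needed below. The integer $m_0$ is chosen to cover these derivatives.

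By \eqref{logt}, $\mathrm{Rm}=\cO(t^2)$, and the fields $Y_a=t^{-1}X_a$ have $\cO(1)$ coefficients. By $(H_s)$ and $n\geq3$, the relative difference of $\tilde g_1$ and $\tilde g_2$ is $\cO(t^2)$. In a parallel frame, the Jacobi field with initial data $(v,v')$ at $x$ takes the values $v\mp v'/2+\cO(t^2)(v,v')$ at $y$ and $z$. Hence the gradients in $y$ and $z$ are $\frac12X\mp\p$, up to $\cO(t^2)$ combinations of $X$ and $\p$. Also
\[
dV_{\tilde g_1}(y)\,dV_{\tilde g_2}(z)=J\,dm,\qquad J=1+\cO(t^2).
\]

Let $\beta=\tau^{(n-2)/2}$ and $q_i=-\beta^{-1}\Delta_{\tilde g_i}\beta=\cO(t^2)$. Then $(\Delta_{\tilde g_i}+q_i)(\beta u)=\beta\tau^2\Delta_{g_i}u$. Put
\[
\hat U=J^{1/2}\beta(y)\beta(z)U,\qquad\hat L_i=J^{1/2}(\Delta_{\tilde g_i}+q_i)J^{-1/2},\qquad S=\tfrac14(\hat L_1+\hat L_2),\qquad Q=\tfrac12(\hat L_2-\hat L_1).
\]
The operators $S$ and $Q$ commute exactly and are symmetric for $dm$. Their models are
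\[
S_0=\tfrac12\p^2+\tfrac18X^2,\qquad Q_0=X\cdot\p .
\]
A symmetric second order operator is determined by its principal symbol and by its action on constants. Therefore
\begin{equation}\label{pert}
\text{$S-S_0$ and $Q-Q_0$ have $\cO(t^2)$ coefficients in the frame $(X,\p)$.}
\end{equation}

In the rest of this proof, $\int$, $\la\cdot,\cdot\ra$, $\|\cdot\|$ and adjoints refer to the measure $e^{-\phi_\eps}dm$. The density $\hat U^2dm$ is comparable to $\tau^{-4}U^2dy\,dz$, and $\hat L_i\hat U$ corresponds to $\tau^2\Delta_{g_i}U$. So it suffices to solve
\begin{equation}\label{goal}
Sv=f_S,\quad Qv=f_Q,\quad\|v\|^2\le C\int t^{-2}(f_S^2+f_Q^2),\qquad\text{when }Qf_S=Sf_Q .
\end{equation}

\emph{Step 2: the commutators.} For real test functions $F,H$, expanding the squares gives
\begin{gather}
\|S^*F+Q^*H\|^2+\|SH-QF\|^2=\|SF\|^2+\|QF\|^2+\|SH\|^2+\|QH\|^2+\mathcal C,\label{horm}\\
\mathcal C=\la[S,S^*]F,F\ra+2\la[Q,S^*]F,H\ra+\la[Q,Q^*]H,H\ra .\notag
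\end{gather}
For a symmetric second order operator $P_j$, let $N_j=[P_j,\Phi]$ and $a_j=\frac12[N_j,\Phi]$. The latter is a function. For any function $f$ of $\Phi$ we have $[P_j,f]=f'N_j+f''a_j$ and $[N_j,f]=2f'a_j$. In particular,
\[
P_j^*=P_j-\theta N_j+(\theta^2-\theta')a_j,\qquad -N_j^*=N_j-2\theta a_j .
\]
If $P_1$ and $P_2$ commute, these rules give $[P_1,P_2^*]=N_1\theta'N_2^*+\cR(P_1,P_2)$, where
\begin{multline}\label{R}
\cR(P_1,P_2)=-\theta[P_1,N_2]+(\theta^2-\theta')[P_1,a_2]\\
+\theta''(a_1N_2-N_1a_2)-(2\theta'^2+2\theta\theta''+\theta''')a_1a_2 .
\end{multline}
The terms $N_1\theta'N_2^*$ contribute $\int\theta'(N_S^*F+N_Q^*H)^2\ge0$ to $\mathcal C$. We discard this square.

The expression \eqref{R} is bilinear in $(P_1,P_2)$ and makes sense for any pair. We compute it for the models. For $S_0$ we have $N=\omega\cdot\p+n/2$, $a=\Phi$ and $[S_0,N]=\p^2$. For $Q_0$ we have $N=\omega\cdot X$ and $a=0$. Moreover,
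\[
[Q_0,\omega\cdot\p]=Q_0,\qquad[Q_0,\omega\cdot X]=X^2+\omega_b\p_a[X_a,X_b].
\]
Integration by parts now gives
\begin{align}
\la\cR(S_0,S_0)F,F\ra&=\int\theta|\p F|^2+\big(\tfrac n2\theta^2-e\big)F^2,\notag\\
\la\cR(Q_0,S_0)F,H\ra&=\int-\theta F\,Q_0H+\theta''\Phi\,F\,\omega\cdot XH,\label{model}\\
\la\cR(Q_0,Q_0)H,H\ra&=\int\theta|XH|^2-\theta\la\mathrm{Rm}(\p H,\omega)\omega,\p H\ra,\notag
\end{align}
where $e=\frac n2\theta'+2\theta''\Phi+(2\theta'^2+2\theta\theta''+\theta''')\Phi^2$. By \eqref{theta}, $|e|\le C\kappa^{-1}(\theta^2+\theta^3|\omega|^2)$.

\emph{Step 3: coercivity.} Put
\[
|F|_\theta=|XF|+|\p F|+\theta|F|,\qquad[H]=|XH|+t|\p H|+t\theta|H|,\qquad\cN=\int\theta\big(|F|_\theta^2+[H]^2\big).
\]
We shall prove that
\begin{equation}\label{coer}
\cN\le C\big(\|SF\|^2+\|SH\|^2+\|QH\|^2+\mathcal C\big).
\end{equation}
Below, $o(1)$ tends to zero with $t_0$, uniformly in $r,s,\eps$, once $\kappa$ is fixed.

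We first compare $S,Q$ with the models. By \eqref{theta}, the terms of order $j=2,1,0$ in \eqref{R} carry factors bounded by $C\theta^{3-j}$. Integrate by parts once and use \eqref{pert}. The errors in the first two lines of \eqref{model} are bounded by
\[
\int\cO(t^2)\,\theta|F|_\theta^2\qquad\text{and}\qquad\int\cO(t^2)\,\theta|F|_\theta|H|_\theta .
\]
The second bound also holds for $\la\theta F,(Q-Q_0)H\ra$. For the third line we use the frame $(Y,\p)$. In it $Q_0$ has $\cO(t)$ coefficients and $Q-Q_0$ has $\cO(t^2)$ coefficients. So the error is bounded by
\[
\int\cO(t^3)\,\theta\big(|YH|+|\p H|+\theta|H|\big)^2=\int\cO(t)\,\theta[H]^2 .
\]
Since $t|H|_\theta\le[H]$, all these errors are $o(1)\cN$.

Next, integrate the vertical divergence of $\theta^2F^2e^{-\phi_\eps}\omega$. For large $\kappa$ this gives, on each fibre,
\begin{equation}\label{poin}
\int\theta^3|\omega|^2F^2\le C(n)\int\big(\theta|\p F|^2+\theta^2F^2\big).
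\end{equation}
Expanding $\int\theta|XH+VH|^2\ge0$ and using \eqref{curv} gives $c\int\theta t^2H^2\le\int\theta|XH|^2$.

Add the inequality $\|QH\|^2\ge2\la\theta F,QH\ra-\|\theta F\|^2$ to $\mathcal C$. It cancels the term $-2\theta F\,Q_0H$ and leaves $(\frac n2-1)\theta^2F^2$, which is positive because $n\ge3$. By \eqref{poin}, the terms containing $e$ and $\theta''$ are absorbed when $\kappa$ is large, depending only on $n$. Fix such a $\kappa$. Then $\theta\le C(1+\theta|\omega|^2)$. Using \eqref{curv} in the last line of \eqref{model}, we obtain
\begin{equation}\label{P}
\mathcal P:=\int\theta\big(|\p F|^2+\theta^2F^2+|XH|^2+t^2|\omega\wedge\p H|^2+t^2H^2\big)\le C\big(\|QH\|^2+\mathcal C\big)+o(1)\cN .
\end{equation}

Three terms of $\cN$ are still missing. First, $S$ is uniformly elliptic in the frame $(X,\p)$. Pairing $SF$ with $\theta F$ gives
\[
\int\theta|XF|^2\le C\big(\|SF\|^2+\mathcal P\big).
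\]
Second, Rellich's identity on the fibres reads
\[
\int t^2\big(\theta|\omega|^2+n-2\big)|\p H|^2=2\int t^2\theta|\omega\wedge\p H|^2+2\la\p^2H,t^2\omega\cdot\p H\ra .
\]
Write $\p^2=2S-\frac14X^2-2(S-S_0)$. The first summand contributes at most $C\|SH\|^2+o(1)\cN$. Each of the other two, paired with $t^2\omega\cdot\p H$, integrates by parts into a quadratic form in first derivatives. These forms are bounded by $\int\cO(t^2)\theta[H]^2$. Hence
\[
\int t^2\theta|\p H|^2\le C\big(\mathcal P+\|SH\|^2\big)+o(1)\cN .
\]
Third, $\theta^2\le\epsilon\,\theta^3|\omega|^2+C_\epsilon$ for every $\epsilon>0$. So \eqref{poin}, applied to $tH$, gives
\[
\int t^2\theta^3H^2\le C\int t^2\theta\big(|\p H|^2+H^2\big).
\]
Combining these three bounds with \eqref{P}, and fixing $t_0$ small, proves \eqref{coer}.

By \eqref{horm}, and by the case $H=0$ of \eqref{coer}, we have
\begin{gather}
\int(F^2+t^2H^2)\le C\big(\|S^*F+Q^*H\|^2+\|SH-QF\|^2\big),\label{two}\\
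\int\theta|F|_\theta^2\le C\|S^*F\|^2.\label{one}
\end{gather}

\emph{Step 4: existence.} By \eqref{two} and the Hahn--Banach theorem, there are $v,b$ with $\|v\|^2+\|b\|^2\le C\int t^{-2}(f_S^2+f_Q^2)$ such that, for all test functions,
\[
\la f_S,F\ra+\la f_Q,H\ra=\la v,S^*F+Q^*H\ra+\la b,SH-QF\ra .
\]
That is, $f_S=Sv-Q^*b$ and $f_Q=Qv+S^*b$. The compatibility condition gives $(SS^*+QQ^*)b=0$. We show that $b=0$, which proves \eqref{goal}.

For fixed $r,s,\eps$, all derivatives of the coefficients of $S$ and $Q$ are bounded, and $\theta$ is comparable to $\delta^{-3}$. Apply interior estimates for the elliptic operator $SS^*+QQ^*$ on balls of radius $c/\theta$. They show that $\theta^{-j}\nabla^jb$ has finite norm for $j\le2$, where $\nabla=(X,\p)$.

Let $\zeta=\zeta_0(\delta/\delta_0)$, where $\zeta_0$ is smooth and positive on $(0,\infty)$, with $\zeta_0(v)=v^6$ for $v\le1$ and $\zeta_0(v)=1$ for $v\ge2$. Put $F=\zeta b$. Then $\theta^{2-j}\nabla^jF$ has finite norm for $j\le2$. By cutting off near $\delta=0$, and at infinity in the complete manifold $(B,\tilde g_1)$, we can approximate $F$ by test functions in these norms. Hence \eqref{one} applies to $F$, and we may test the equation for $b$ with $\zeta F$:
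\[
\sum_{P=S,Q}\big\la\zeta P^*(\zeta^{-1}F),\ \zeta^{-1}P^*(\zeta F)\big\ra=0 .
\]
Each factor differs from $P^*F$ by a function supported in $\{\delta\le2\delta_0\}$ and bounded by $C\delta^{-1}|F|_\theta$. On this set $\delta^{-2}\le2\delta_0\theta$. Therefore
\[
\|S^*F\|^2\le C\delta_0\int\theta|F|_\theta^2 ,
\]
with $C$ independent of $\delta_0$. For small $\delta_0$, \eqref{one} forces $F=0$, and so $b=0$. Finally, $v$ is smooth because $S$ is elliptic.
\end{proof}

\subsection{Shrinking the tubes}

\begin{proof}[Proof of Proposition \ref{smooth}]
We keep the setting of Subsection \ref{tubes}, with $t_0$ fixed by Proposition \ref{L2}. Choose $\varrho$ so small that the set $\{z\in\supp\chi,\ |y-z|\le2\varrho\}$ is contained in $\cT_0(1/8)$. By \eqref{geom}, $t_s=t_0$ on a fixed neighbourhood of $\cU\cap\supp\nabla\chi$. So we can also arrange that the part of this set with $z$ near $\cU\cap\supp\nabla\chi$ lies in $\cT_s(1/8)$ for every $s$. Let $k$ be the kernel of Lemma \ref{kernel}(b). Constants may now depend on $t_0$ and $\varrho$, but not on $r$ or $s$. The dilation $r$ is chosen last.

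\emph{Step 1: an identity.} Define
\begin{gather*}
\cD U(z)=U(z,z)-\int k(y,z)U(y,z)\,dy,\\
\mu(U)=\int\chi(z)\big[(L_2^y-L_1^y)U\big](z,z)\,dz-\int_{\cU}\cD\big([L_2,\chi(z)]U\big)\,dz .
\end{gather*}
The functional $\mu$ does not depend on $s$, and it involves only the values of $U$ in $\cT_s(1/8)$. We claim that
\begin{equation}\label{ident}
\int\chi\,\cD(L_2U)\,dz=\mu(U)\qquad\text{if }L_1U=0\text{ in }\cT_0(1/2).
\end{equation}
Indeed, $\iint k\,L_2(\chi U)=\iint(L_1k')\,\chi U=0$. By the symmetry of $L_2$,
\[
\int\big[L_2^z(\chi U)\big](z,z)\,dz=\int\chi\,[L_2^yU](z,z)\,dz .
\]
So $\int\cD(L_2(\chi U))\,dz$ equals the first term of $\mu(U)$. Finally, $\cD([L_2,\chi]U)$ vanishes on $W$ by \eqref{repro}. This proves \eqref{ident}.

Assume $(H_s)$, and let $L_1U=0$ and $L_2U=f$ in $\cT_s(1/4)$. By interior estimates in $y$, the first integrand in $\mu(U)$ is at most
\[
C\,t^{(n+1)/2}\,\tau^{-2-n/2}\|U(\cdot,z)\|_{L^2(B_{c\tau}(z))}\le C\tau^{-2}\|U(\cdot,z)\|_{L^2(B_{c\tau}(z))}.
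\]
The second term is bounded by using $|k|\le C$ and Caccioppoli's inequality in $z$. Thus
\begin{equation}\label{mubound}
|\mu(U)|^2\le C\iint_{\cT_s(1/4)}\big(\tau^{-4}U^2+f^2\big)\,dy\,dz .
\end{equation}

Let $\mathcal V_s(a)$ be the space of joint solutions in $\cT_s(a)$ with $\iint\tau^{-4}U^2<\infty$. We shall prove, for all $s\ge0$, the statement
\begin{equation}\tag{$I_s$}
(H_s)\text{ holds, and }\mu=0\text{ on }\mathcal V_s(7/8).
\end{equation}
For small $r$, $(I_0)$ follows from $h\to0$ and \eqref{ident}. Assume now $(I_s)$.

\emph{Step 2: $\mu=0$ on $\mathcal V_s(3/4)$.} Let $U\in\mathcal V_s(3/4)$. Let $\zeta$ be a smooth function of $d$, equal to $1$ for $d\le5/8$ and to $0$ for $d\ge0.7$. The functions $f_i=L_i(\zeta U)$ are compatible and supported in $\{5/8\le d\le0.7\}$. They satisfy $\iint t^{-2}f_i^2<\infty$, by interior estimates and because $\inf t_s>0$.

Let $U_\eps$ be the solution given by Proposition \ref{L2}. The right-hand side of \eqref{est} tends to zero with $\eps$, while $\phi_\eps$ stays fixed on $\cT_s(1/4)$. By \eqref{mubound}, $\mu(U_\eps)\to0$. But $\zeta U-U_\eps\in\mathcal V_s(7/8)$, so $\mu(U)=\mu(U_\eps)$. Hence $\mu(U)=0$.

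\emph{Step 3: an estimate for $w^j-Tw^j$.} Let $w$ be one of the $w^j$. Let $\ell_z$ be the affine function of $\xi$ having the same $1$-jet as $w$ at $z$. For $\varphi\in C_c^\infty(E)$, put
\[
f(y,z)=\varphi(z)\big(w(y)-\ell_z(y)\big).
\]
Then $L_1f=0$ and $|f|\le C|\varphi(z)||y-z|^2$. The constants and the functions $\xi^a$ solve both equations, so \eqref{pairs} gives $\cD f=\varphi\,(w-Tw)$.

Use Proposition \ref{L2}, with $\eps=1/32$, to solve $L_1U=0$, $L_2U=f$ in $\cT_0(1)$ and in $\cT_s(1)$. Call the solutions $U_0$ and $U_s$. Their difference lies in $\mathcal V_s(7/8)$. By \eqref{ident}, $(I_s)$, \eqref{mubound} and \eqref{est},
\[
\Big|\int\varphi\,(w-Tw)\Big|^2=|\mu(U_0)|^2=|\mu(U_s)|^2\le C\iint_{\cT_s(1)}t^{-2}f^2\le C\int t^{n+2}\varphi^2 .
\]
Therefore
\begin{equation}\label{gain}
\|t^{-n/2-1}(w-Tw)\|_{L^2(E)}\le C .
\end{equation}

Let $E'=\{x_n\ge1/4,\ |x|\le2/3\}$, and choose $\nu>0$ with $\nu(m_0+3+n/2)\le1/4$. For $x\in E'$ and small $c$, the ball of radius $l=c\,t(x)^\nu$ about $x$ lies in $E$. By \eqref{logt}, $t$ is comparable to $t(x)$ on it. On this ball we use the interpolation inequality
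\[
|\p^\alpha u(x)|\le Cl^{-|\alpha|}\big(l^{-n/2}\|u\|_{L^2}+l^m\|u\|_{C^m}\big),
\]
with $m$ so large that $\nu(m-m_0-3)\ge n$. The function $w-Tw$ is bounded in $C^m$. So \eqref{gain} yields
\begin{equation}\label{point}
|\p^\alpha(w-Tw)|\le Ct^{n/2+3/4}\quad\text{on }E',\qquad|\alpha|\le m_0+3 .
\end{equation}

\emph{Step 4: improving the bound on $h$.} Push both conductivities forward by $\xi$. In these coordinates they are divergence free, and $L_i=\sigma_i^{ab}\p_a\p_b$. Write $\sigma_2=\gamma\sigma_1+\sigma^\perp$, with $\gamma$ scalar and $\sigma^\perp$ orthogonal to $\sigma_1$ as a matrix. Since $L_1w^j=0$ and $L_2Tw^j=0$,
\[
(\sigma^\perp)^{ab}\p_a\p_bw^j=L_2(w^j-Tw^j).
\]
For small $r$, the Hessians of the $w^j$ form a basis of the orthogonal complement of $\sigma_1$, with uniform bounds. By \eqref{point}, $\sigma^\perp$ and its derivatives up to order $m_0+1$ are bounded by $Ct^{n/2+3/4}$ on $E'$. Taking the divergence gives $\sigma_1\nabla\gamma=-\dv\sigma^\perp$. So the same bound holds for $\nabla\gamma$, up to order $m_0$.

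Back in the coordinates of $B$, the outward radial segment from a point of $E'$ to the sphere $|x|=2/3$ stays in $E'$. The function $t$ does not increase along it. By \eqref{geom} it ends in $W$, where $\gamma=1$. Integrating $\nabla\gamma$ along this segment, we obtain
\[
|\p^\alpha(\chi_1h)|\le Ct^{n/2+3/4},\qquad|\alpha|\le m_0,
\]
on $E'$. On the rest of $\supp(\chi_1h)$ we have $t=t_0$ by \eqref{geom}, so this bound holds in all of $B$.

Its exponent is strictly larger than $(n+1)/2$, and the left-hand side tends to zero uniformly as $r\to0$. We can therefore fix $r$, \emph{independently of $s$}, so that
\begin{equation}\label{better}
|\p^\alpha(\chi_1h)|\le(t_s/2)^{(n+1)/2}\quad\text{in }B,\qquad|\alpha|\le m_0 .
\end{equation}

\emph{Step 5: conclusion.} Let $s'>s$ be such that $t_{s'}\ge\frac67t_s$ on $B$. Then \eqref{better} implies $(H_{s'})$. Moreover $\cT_s(3/4)\subset\cT_{s'}(7/8)$, so Step 2 shows that $\mu=0$ on $\mathcal V_{s'}(7/8)$. Thus $(I_s)$ implies $(I_{s'})$.

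Since $\log t_s$ is locally Lipschitz in $s$, uniformly on $B$, every value of $s$ is reached in finitely many such steps. Letting $s\to\infty$ in $(H_s)$ gives $\chi_1h=0$ on $\{|x|^2\ge1/5\}$. As $|p|^2=1/4$ and $\chi_1=1$ near $p$, the conductivities agree near $p$. Undoing the changes of variables of Subsection \ref{tubes} gives the required diffeomorphism.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{A} G. Alessandrini, Stable determination of conductivity by boundary measurements, \emph{Appl. Anal.} 27 (1988), 153--172.

\bibitem{AdHG} G. Alessandrini, M. V. de Hoop and R. Gaburro, Uniqueness for the electrostatic inverse boundary value problem with piecewise constant anisotropic conductivities, \emph{Inverse Problems} 33 (2017), 125013.

\bibitem{AdHGS} G. Alessandrini, M. V. de Hoop, R. Gaburro and E. Sincich, EIT in a layered anisotropic medium, \emph{Inverse Probl. Imaging} 12 (2018), 667--676.

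\bibitem{ARRV} G. Alessandrini, L. Rondi, E. Rosset and S. Vessella, The stability for the Cauchy problem for elliptic equations, \emph{Inverse Problems} 25 (2009), 123004.

\bibitem{AV} G. Alessandrini and S. Vessella, Lipschitz stability for the inverse conductivity problem, \emph{Adv. in Appl. Math.} 35 (2005), 207--241.

\bibitem{ALP} K. Astala, M. Lassas and L. P\"aiv\"arinta, Calder\'on's inverse problem for anisotropic conductivity in the plane, \emph{Comm. Partial Differential Equations} 30 (2005), 207--224.

\bibitem{C} A. P. Calder\'on, On an inverse boundary value problem, in \emph{Seminar on Numerical Analysis and its Applications to Continuum Physics}, Soc. Brasil. Mat., Rio de Janeiro, 1980, 65--73.

\bibitem{Ca1} C. I. C\^arstea, H\"older stability from exact uniqueness for finite-dimensional analytic inverse problems, arXiv:2605.06354.

\bibitem{Ca2} C. I. C\^arstea, The Calder\'on problem for piecewise polynomial anisotropic conductivities on partitions with many flat faces, arXiv:2606.15977.

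\bibitem{FGS} S. Foschiatti, R. Gaburro and E. Sincich, Stability for the Calder\'on's problem for a class of anisotropic conductivities via an ad hoc misfit functional, \emph{Inverse Problems} 37 (2021), 125007.

\bibitem{GS} R. Gaburro and E. Sincich, Lipschitz stability for the inverse conductivity problem for a conformal class of anisotropic conductivities, \emph{Inverse Problems} 31 (2015), 015008.

\bibitem{H1} L. H\"ormander, \emph{Linear Partial Differential Operators}, Springer, 1963.

\bibitem{H2} L. H\"ormander, $L^2$ estimates and existence theorems for the $\bar\partial$ operator, \emph{Acta Math.} 113 (1965), 89--152.

\bibitem{KV1} R. Kohn and M. Vogelius, Identification of an unknown conductivity by means of measurements at the boundary, \emph{SIAM-AMS Proc.} 14 (1984), 113--123.

\bibitem{KV2} R. Kohn and M. Vogelius, Determining conductivity by boundary measurements II. Interior results, \emph{Comm. Pure Appl. Math.} 38 (1985), 643--667.

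\bibitem{LLS} M. Lassas, T. Liimatainen and M. Salo, The Poisson embedding approach to the Calder\'on problem, \emph{Math. Ann.} 377 (2020), 19--67.

\bibitem{LTU} M. Lassas, M. Taylor and G. Uhlmann, The Dirichlet-to-Neumann map for complete Riemannian manifolds with boundary, \emph{Comm. Anal. Geom.} 11 (2003), 207--221.

\bibitem{LaU} M. Lassas and G. Uhlmann, On determining a Riemannian manifold from the Dirichlet-to-Neumann map, \emph{Ann. Sci. \'Ecole Norm. Sup.} 34 (2001), 771--787.

\bibitem{LeU} J. M. Lee and G. Uhlmann, Determining anisotropic real-analytic conductivities by boundary measurements, \emph{Comm. Pure Appl. Math.} 42 (1989), 1097--1112.

\bibitem{LiV} Y. Y. Li and M. Vogelius, Gradient estimates for solutions to divergence form elliptic equations with discontinuous coefficients, \emph{Arch. Ration. Mech. Anal.} 153 (2000), 91--151.

\bibitem{Lin} Y.-H. Lin, The anisotropic Calder\'on problem: rigidity near the Euclidean metric, arXiv:2609.17261.

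\bibitem{Lio} W. R. B. Lionheart, Conformal uniqueness results in anisotropic electrical impedance imaging, \emph{Inverse Problems} 13 (1997), 125--134.

\bibitem{LSW} W. Littman, G. Stampacchia and H. F. Weinberger, Regular points for elliptic equations with discontinuous coefficients, \emph{Ann. Scuola Norm. Sup. Pisa} 17 (1963), 43--77.

\bibitem{Lo} S. \L ojasiewicz, \emph{Ensembles semi-analytiques}, IHES, 1965.

\bibitem{Ma} N. Mandache, Exponential instability in an inverse problem for the Schr\"odinger equation, \emph{Inverse Problems} 17 (2001), 1435--1444.

\bibitem{MS} S. Mu\~noz-Thon and P. Stefanov, Local rigidity of conformally Euclidean metrics for the anisotropic Calder\'on problem, arXiv:2609.13400.

\bibitem{O1} OpenAI, Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{O2} OpenAI, Nonuniqueness for bounded measurable scalar conductivities in three dimensions, preprint, September 2026, \texttt{github.com/openai/math}.

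\bibitem{PSU} G. P. Paternain, M. Salo and G. Uhlmann, Invariant distributions, Beurling transforms and tensor tomography in higher dimensions, \emph{Math. Ann.} 363 (2015), 305--362.

\bibitem{SU} J. Sylvester and G. Uhlmann, A global uniqueness theorem for an inverse boundary value problem, \emph{Ann. of Math.} 125 (1987), 153--169.

\bibitem{Z} A. Zeriahi, Bases communes dans certains espaces de fonctions harmoniques et fonctions s\'epar\'ement harmoniques sur certains ensembles de $\mathbb C^n$, \emph{Ann. Fac. Sci. Toulouse Math.} 4 (1982), 75--102.

\end{thebibliography}

\end{document}
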